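\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PI}{(\mathrm{P}_g)}
\newcommand{\Ga}{(\mathrm{G}_g)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Spectral curves and the irreducibility of the Garnier systems\\
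and of the first Painlev\'e hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $g\geq 2$ and all values of the parameters, the generic
solutions of the Garnier system in $g$ variables and of the $g$-th equation of
the first Painlev\'e hierarchy are irreducible. Over any larger differential
field such a solution is either algebraic or of transcendence degree $2g$, and
it cannot be obtained from linear equations, abelian functions and equations of
lower order. Generic solutions which are algebraically independent in pairs are
algebraically independent. The proof splits the Lax pair over the function field
of its spectral curve. This identifies the variational equation, over a field of
Puiseux series, with the Gauss--Manin connection of that curve, and shows that
its differential Galois group is $\Sp(2g)$.
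\end{abstract}

\section{Introduction}

The Painlev\'e equations are the first members of infinite families of equations
that govern isomonodromic deformations. In this paper we show that the higher
members of two of these families define new transcendental functions. Both
families have the form
\begin{equation}\label{eq-Lax}
A'=\partial_\lambda B+[B,A],
\end{equation}
the compatibility condition of $\partial_\lambda\Psi=A\Psi$ and $\Psi'=B\Psi$,
where $A$ and $B$ are $2\times2$ matrices, rational in the spectral parameter
$\lambda$. The first family is the \emph{first Painlev\'e hierarchy} $\PI$
\cite{Ku97,Ta07}. Its $g$-th member has order $2g$, and it begins with
Painlev\'e I. The second consists of the \emph{Garnier systems} $\Ga$
\cite{Ga12,IKSY}, which deform Fuchsian equations with $g+3$ singular points.
Along any path in the space of times, $\Ga$ is a system of order $2g$, and
$(\mathrm G_1)$ is Painlev\'e VI. The definitions are recalled in
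Section~\ref{sec-eq}.

The irreducibility problem asks whether the solutions can be expressed through
linear equations, abelian functions and equations of lower order. For
Painlev\'e I it was settled by Nishioka \cite{Ni} and Umemura \cite{Um}. The
other Painlev\'e equations followed; see \cite{NO,Wa} and the account in
\cite{NP}. A second approach, through the Galois groupoid, is due to Casale
\cite{Ca}, Cantat and Loray \cite{CL}, and Casale and Weil \cite{CW}. All these
results concern equations of order two. In higher order, Kudryashov \cite{Ku99}
and Cosgrove \cite{Co} proposed equations such as $(\mathrm P_2)$ as sources of
new transcendents, and Mazzocco \cite{Ma02} studied the classical solutions of
the Garnier systems. The theorems of Jaoui \cite{Ja} and of DeVilbiss and Freitag
\cite{DF} concern equations with generic coefficients and do not apply here. We
know of no $g\geq2$ for which irreducibility has been proved in either family.

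Our starting point is the work of Morales-Ruiz, Rueda and Zurro \cite{MRZ} on
algebro-geometric Schr\"odinger operators. They do not fix the spectral
parameter, but extend the coefficients by the function field of the spectral
curve. They determine the constants of the extended field, and find there an
intrinsic first order factor of the operator. Their setting is \eqref{eq-Lax}
without the term $\partial_\lambda B$, so that the curve is constant. When this
term is present the curve moves. We show that it moves slowly when the solution
is large, that the intrinsic factor survives as a formal series, and that the
motion of the curve is what forces irreducibility.

From now on $g\geq2$, and $K$ is an arbitrary differential field of
characteristic zero containing the coefficients of the equation. A solution $y$
has $2g$ coordinates. It is \emph{generic over $K$} if they are algebraically
independent over $K$. Let $y$ be a solution of $\PI$ or $\Ga$ which is generic
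over $K$.

\begin{mainthm}\label{thm-A}
There is a differential field of Puiseux series, containing $K(y)$, over which
the variational equation along $y$ is isomorphic to the Gauss--Manin connection
of the spectral curve.
\end{mainthm}

The monodromy of the spectral curves then controls the Picard--Vessiot theory of
the variational equation.

\begin{mainthm}\label{thm-B}
Over the algebraic closure of $K(y)$, the variational equation along $y$ is
irreducible, and its differential Galois group is $\Sp(2g)$.
\end{mainthm}

It is essential that $K$ is arbitrary in Theorem~\ref{thm-B}. Together with a
structure theorem of Moosa and Pillay \cite{MP}, this gives our main result.

\begin{mainthm}\label{thm-C}
Let $K'$ be a differential field containing $K$.
\begin{enumerate}
\item Either $y$ is algebraic over $K'$, or $y$ is generic over $K'$.
\item Suppose that $K'$ is reached from $K$ by finitely many differential
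extensions, each of which has transcendence degree less than $2g$, or is
generated by solutions of a linear differential equation, or is strongly normal.
Then $y$ is generic over $K'$.
\end{enumerate}
\end{mainthm}

Strongly normal extensions \cite{Ko} account for abelian functions. Thus part 2
is irreducibility in the sense of Nishioka and Umemura, with all equations of
order less than $2g$ allowed as auxiliary equations. In particular the six
Painlev\'e transcendents do not help to solve $\PI$ or $\Ga$. Our last result
concerns relations among several solutions.

\begin{mainthm}\label{thm-D}
Let $y_1,\dots,y_n$ be solutions, each generic over $K$, of equations from the
two families, with possibly different parameters and different values of
$g\geq2$. If the fields $K(y_i)$ are algebraically independent over $K$ in
pairs, then they are algebraically independent over $K$. Two solutions with
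different values of $g$ are always independent.
\end{mainthm}

No condition is imposed on the parameters. The theorems are about generic
solutions, which include the analytic solutions with very general initial values
(Corollary~\ref{cor-analytic}). Some such restriction is needed, since for
special exponents the Garnier systems have classical solutions \cite{Ma02}.

Several ingredients are known. The isospectral limit of the Garnier system is
due to Garnier \cite{Ga19}, and the slow motion of its spectral curve is the
subject of Whitham theory \cite{Ta98}. The series $Y$ of Section~\ref{sec-var}
is the formal WKB projector, see for instance \cite{BBE}. For Painlev\'e I,
periods of the WKB form appear as first integrals in \cite{Iw,BM}. Filtrations by
weight go back to \cite{Ni,Um}, and the use of variational equations to prove
irreducibility to \cite{CW,Ja}. What we add is the comparison in
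Theorem~\ref{thm-A} and the descent argument of Sections~\ref{sec-field} and
\ref{sec-GM}, which turns the slow motion into an algebraic obstruction.

\medskip
\noindent\emph{The paper is organized as follows.} Section~\ref{sec-eq} defines
the two families. Section~\ref{sec-field} constructs the differential field of
the spectral curve and determines the constants of its leading derivation.
Section~\ref{sec-GM} shows that the Gauss--Manin connection stays irreducible
along a generic solution. Theorems~\ref{thm-A} and \ref{thm-B} are proved in
Section~\ref{sec-var}, and Theorems~\ref{thm-C} and \ref{thm-D} in
Section~\ref{sec-irr}. Section~\ref{sec-conc} contains concluding remarks. Two
appendices treat the monodromy of the curves and the input from model theory.

\medskip
\noindent\textbf{Notation.} For differential Galois theory we refer to
\cite{VPS}. Differential fields that occur together are subfields of a common
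differential field. The derivation is written $\partial a=a'$, and
$\lambda'=0$. For a polynomial $U$ we write $U_\lambda=\partial_\lambda U$. A bar
denotes algebraic closure.

\section{The first Painlev\'e hierarchy and the Garnier systems}\label{sec-eq}

Each equation is specified by a constant $\theta_\infty\in K$ and two polynomials
$\Delta,F_*\in K[\lambda]$. The unknown is $y=(u_1,\dots,u_g,v_1,\dots,v_g)$. Put
\[
U=\lambda^g+\sum_{j=1}^g u_j\lambda^{g-j},\qquad
V=\theta_\infty\lambda^{g+1}+\sum_{j=1}^g v_j\lambda^{g-j}.
\]
When $U$ is prime to $\Delta$, there are unique polynomials $W$ and
$h=\sum_{j=1}^g h_j\lambda^{g-j}$ with
\begin{equation}\label{eq-F}
V^2+UW=F,\qquad F:=F_*+\Delta h .
\end{equation}
We set
\[
M=\begin{pmatrix}V&U\\ W&-V\end{pmatrix},\qquad A=\Delta^{-1}M .
\]

\subsection*{The hierarchy $\PI$}
Let $K$ contain constants $c_1,\dots,c_g$ and an element $x$ with $x'=1$. Take
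$\theta_\infty=0$, $\Delta=1$ and
\[
F_*=\lambda^{2g+1}+c_1\lambda^{2g}+\dots+c_g\lambda^{g+1}+x\lambda^g .
\]
Then $W$ is monic of degree $g+1$. Let $q=\lambda+u$ be the quotient of $W$ by
$U$, and let $B=\left(\begin{smallmatrix}0&1\\ q&0\end{smallmatrix}\right)$.
Equation \eqref{eq-Lax} reads
\begin{equation}\label{eq-P}
U'=-2V,\qquad V'=W-qU,\qquad W'=2qV+1 .
\end{equation}
The first two equations express $y'$ as a polynomial in $y$. They give
$F'=U(W'-2qV)$. Since $F'=\lambda^g+h'$ is monic of degree $g$, the third
equation follows, and $F'=U$. Thus
\begin{equation}\label{eq-hP}
h_j'=u_j,\qquad j=1,\dots,g .
\end{equation}
Eliminating $V$ and $W$ gives $F=qU^2-\frac12UU''+\frac14(U')^2$. The
coefficients of $\lambda^{2g},\dots,\lambda^{g+1}$ in this identity express
$u_1,\dots,u_g$ as differential polynomials in $u$. The coefficient of
$\lambda^g$ is the usual scalar equation of order $2g$ for $u$, and $K(y)$ is the
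differential field generated by $u$ over $K$.

\subsection*{The Garnier system $\Ga$}
Let $K$ contain constants $\theta_1,\dots,\theta_{g+2},\theta_\infty$ and
distinct elements $t_1,\dots,t_{g+2}$. We assume that $t_{g+1}=0$, $t_{g+2}=1$,
and that some $t_i'$ is nonzero. For instance, $t_1$ may be the independent
variable and the other times constant. Take $\Delta=\prod_i(\lambda-t_i)$, and
define $F_*$ by
\[
\deg\,(F_*-\theta_\infty^2\lambda^g\Delta)\leq g+1,\qquad
F_*(t_i)=\theta_i^2\,\Delta_\lambda(t_i)^2 .
\]
Then $\deg W\leq g+1$, so
\[
A=\sum_i\frac{A_i}{\lambda-t_i},\qquad A_i=\frac{M(t_i)}{\Delta_\lambda(t_i)} .
\]
The eigenvalues of $A_i$ are $\pm\theta_i$, and those of $\sum A_i$ are
$\pm\theta_\infty$. The shape of $U$ and $V$ says that the coefficients of
$\lambda^{g+1}$ and $\lambda^g$ in $M$ have first rows $(\theta_\infty,0)$ and
$(0,1)$. A general tuple $(A_i)$ with the given eigenvalues is conjugate to
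exactly one tuple of this shape. Put
\begin{equation}\label{eq-BG}
B=-\sum_j\frac{t_j'A_j}{\lambda-t_j}+C,\qquad
C=\begin{pmatrix}c&0\\ e&-c\end{pmatrix},
\end{equation}
with $C$ independent of $\lambda$. Then \eqref{eq-Lax} is the Schlesinger system
in a moving frame:
\[
A_i'=\sum_{j\neq i}\frac{t_i'-t_j'}{t_i-t_j}\,[A_j,A_i]+[C,A_i].
\]
It preserves the eigenvalues and the first row of $\sum A_i$. The term with $C$
adds $(-e,2c)$ to the derivative of the first row of the coefficient of
$\lambda^g$ in $M$. So exactly one $C$ preserves the shape, and its entries are
polynomials over $K$ in the entries of the $A_i$. The resulting equation for $y$
is the Garnier system. Its classical unknowns are the roots of $U$; see
\cite[Chapter 3]{IKSY}.

\medskip
Both equations are Hamiltonian \cite{IKSY,Ta07}. If $y$ is generic over $K$, then
$L=K(y)$ is a field of rational functions in $2g$ variables, with a derivation
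determined by the equation.

\begin{defi}
The \emph{variational equation} along $y$ is the differential module
$\cT=\mathrm{Der}_K(L)$, with the operator $\delta\mapsto[\partial,\delta]$. Its
dual is $\Omega_{L/K}$, with the operator determined by $\partial(da)=d(a')$.
\end{defi}

\section{The differential field of the spectral curve}\label{sec-field}

Let $\lambda_1,\dots,\lambda_g\in\overline L$ be the roots of $U$. By
\eqref{eq-F} we have $V(\lambda_i)^2=F(\lambda_i)$. Hence $\overline L$ is
algebraic over $K(h_1,\dots,h_g,\lambda_1,\dots,\lambda_g)$, and these $2g$
elements are algebraically independent over $K$. We now make $y$ large.

Take new indeterminates $\tilde h_j,\tilde\lambda_i$, and let $E$ be the
algebraic closure of the field they generate over $K$. Let
$\bbE=\bigcup_nE((\eps^{1/n}))$, an algebraically closed field. Choose a
$K$-embedding $\overline L\subset\bbE$ such that
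\[
\begin{array}{lll}
\PI:&\lambda_i=\eps^{-2}\tilde\lambda_i,&h_j=\eps^{-2g-2-2j}\,\tilde h_j,\\[2pt]
\Ga:&\lambda_i=\tilde\lambda_i,&h_j=\eps^{-2}\,\tilde h_j .
\end{array}
\]
Let $\partial_K$ be the derivation of $E$ which extends that of $K$ and kills all
$\tilde h_j$ and $\tilde\lambda_i$. It acts on $\bbE$ coefficientwise, as do the
partial derivatives $\partial/\partial\tilde h_j$ and
$\partial/\partial\tilde\lambda_i$. For unique $a_j,b_i\in\bbE$, the derivation
\begin{equation}\label{eq-D}
D=\partial_K+\sum_j a_j\frac{\partial}{\partial\tilde h_j}
+\sum_i b_i\frac{\partial}{\partial\tilde\lambda_i}
\end{equation}
agrees with $\partial$ on $h_j$ and $\lambda_i$, and therefore on $\overline L$.
Note that $D\eps=0$. The module $\cT\otimes_L\bbE$ is the $\bbE$-span of the $2g$
partial derivatives, with the operator $\delta\mapsto[D,\delta]$.

We rescale the Lax pair accordingly:
\[
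\begin{array}{llll}
\PI:&\tilde\lambda=\eps^2\lambda,&
(\tilde U,\tilde V,\tilde W)=\eps^{2g}(U,\eps V,\eps^2W),&m=2g+3,\\[2pt]
\Ga:&\tilde\lambda=\lambda,&
(\tilde U,\tilde V,\tilde W)=(U,\eps V,\eps^2W),&m=1 .
\end{array}
\]
Form $\tilde M$, $\tilde A$ and $\tilde F=\tilde V^2+\tilde U\tilde W$ from these
polynomials in $\tilde\lambda$, and put
$\tilde B=\left(\begin{smallmatrix}\eps B_{11}&B_{12}\\
\eps^2B_{21}&\eps B_{22}\end{smallmatrix}\right)$.
\emph{Until the end of Section~\ref{sec-var} we use only the rescaled objects,
and we drop the tildes.} Equation \eqref{eq-Lax} becomes
\begin{equation}\label{eq-Laxeps}
\eps DA=\eps^m\partial_\lambda B+[B,A].
\end{equation}
For $\PI$ we still have $B_{12}=1$. For $\Ga$ the matrix $B$ still has the form
\eqref{eq-BG}. Moreover $U=\prod(\lambda-\lambda_i)$, and
$F\in K[h_1,\dots,h_g][\eps,\lambda]$ is congruent modulo $\eps^2$ to
\[
F_0=\lambda^{2g+1}+h\quad\text{for }\PI,\qquad F_0=\Delta h\quad\text{for }\Ga .
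\]

Let $k\subset E$ be the algebraic closure of $K(h_1,\dots,h_g)$. The polynomial
$F_0\in k[\lambda]$ has degree $2g+1$ and simple roots. The \emph{spectral curve}
is the smooth projective curve of genus $g$ over $k$ given by
\[
\Gamma:\ \mu^2=F_0(\lambda).
\]
It has one point $\infty$ at infinity. Its Jacobian $J$ is simple, by
Proposition~\ref{prop-mono}.

Since $F_0(\lambda_i)\neq0$, the square root $V(\lambda_i)$ of $F(\lambda_i)$ lies
in $E[[\eps]]$. Call its constant term $\mu_i$. By interpolation and division by
$U$, the polynomials $V$ and $W$ have coefficients in $E[[\eps]]$. Their
constant terms satisfy
\[
V_0^2+UW_0=F_0,\qquad \deg V_0<g,\qquad V_0(\lambda_i)=\mu_i .
\]
The points $(\lambda_i,\mu_i)$ are independent generic points of $\Gamma$ over
$k$. So $E$ is the algebraic closure of $k(J)$. Let $\Theta\subset J$ be the
theta divisor, formed by the classes of $P_1+\dots+P_{g-1}-(g-1)\infty$. We use
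three classical facts \cite[Chapter IIIa]{Mu}.
\begin{itemize}
\item The coefficients of $U$, $V_0$ and $W_0$ are regular on $J\setminus\Theta$.
\item The forms $\omega_s=\sum_i\lambda_i^s\,d\lambda_i/\mu_i$, $0\leq s<g$, are a
basis of the invariant forms on $J$.
\item The order of a function along $\Theta$ is its order as $(\lambda_g,\mu_g)$
tends to $\infty$, the other points being generic. Here $\lambda_g$ has a double
pole.
\end{itemize}

The next two lemmas separate the fast motion along $J$ from the slow motion of
the curve.

\begin{lem}\label{lem-fast}
We have $\eps b_i\in E[[\eps]]$. If $\beta_i$ is the constant term of $\eps b_i$,
then $D_0=\sum\beta_i\,\partial/\partial\lambda_i$ is a nonzero translation
invariant vector field on $J$.
\end{lem}

\begin{proof}
Evaluating the $(1,2)$ entry of \eqref{eq-Laxeps} at $\lambda=\lambda_i$ gives
\[
\eps b_i=\frac{(2B_{12}V-\eps^m\Delta\,\partial_\lambda B_{12})(\lambda_i)}
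{U_\lambda(\lambda_i)} .
\]
Here $B_{12}=1$ for $\PI$, and
$B_{12}=\sum_jt_j'U(t_j)/\bigl(\Delta_\lambda(t_j)(t_j-\lambda)\bigr)$ for $\Ga$.
Hence $\eps b_i\in E[[\eps]]$ and
$\beta_i=2B_{12}(\lambda_i)\mu_i/U_\lambda(\lambda_i)$. By Lagrange interpolation,
$\omega_s(D_0)=2\kappa_s$, where
\begin{equation}\label{eq-kappa}
\kappa_s=\delta_{s,g-1}\quad\text{for }\PI,\qquad
\kappa_s=\sum_j\frac{t_j'\,t_j^s}{\Delta_\lambda(t_j)}\quad\text{for }\Ga .
\end{equation}
These values lie in $k$, so $D_0$ is invariant.

It remains to see that some $\kappa_s$ is nonzero for $\Ga$. The bilinear form
$\sum_j\xi_j\eta_j/\Delta_\lambda(t_j)$ on $K^{g+2}$ is nondegenerate. The
orthogonal complement of the vectors $(t_j^s)_j$, $0\le s<g$, has dimension two
and is spanned by $(1)_j$ and $(t_j)_j$. If all $\kappa_s$ vanished, $t_j'$ would
be an affine function of $t_j$. This function vanishes at $t_{g+1}=0$ and
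$t_{g+2}=1$, so all $t_j'$ would be zero.
\end{proof}

\begin{lem}\label{lem-slow}
We have $a_j\in\eps^{m-1}E[[\eps]]$. Let $r_j$ be the coefficient of $\eps^{m-1}$
in $a_j$. Then $r_j\in H^0(J,\cO_J(2\Theta))$, and $1,r_1,\dots,r_g$ are linearly
independent over $k$.
\end{lem}

\begin{proof}
Put $r(\lambda)=\sum r_j\lambda^{g-j}$ and
$\widehat U(\lambda)=\prod_{i<g}(\lambda-\lambda_i)$. We show that the $r_j$ are
regular on $J\setminus\Theta$ and that, as $\lambda_g\to\infty$,
\begin{equation}\label{eq-lead}
r(\lambda)=\gamma\,\widehat U(\lambda)\,\lambda_g+O(\lambda_g^{1/2}),
\end{equation}
with $\gamma\in k(\lambda_1,\dots,\lambda_{g-1})$ nonzero. The $g$ coefficients of
$\widehat U$ are linearly independent over $k$. So every nontrivial combination of
the $r_j$ will have a pole of order exactly two along $\Theta$, which proves the
lemma.

For $\PI$, equation \eqref{eq-hP} gives $a_j=\eps^{m-1}u_j$. Thus
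$r=U-\lambda^g$, and \eqref{eq-lead} holds with $\gamma=-1$.

For $\Ga$, we have $F/\Delta^2=\frac12\tr A^2$. By \eqref{eq-Laxeps} and
\eqref{eq-BG},
\[
D(F/\Delta^2)=\tr(A\,\partial_\lambda B)
=\sum_j\frac{t_j'\tr(AA_j)}{(\lambda-t_j)^2}.
\]
Also $F/\Delta^2-h/\Delta\in\eps^2K(\lambda)$. Hence $a_j\in E[[\eps]]$ and
\begin{equation}\label{eq-r}
r(\lambda)=\sum_jt_j'\left(
\frac{P(\lambda,t_j)}{\Delta_\lambda(t_j)(\lambda-t_j)^2}
-\frac{h(\lambda)}{\lambda-t_j}\right),
\end{equation}
where $P(\lambda,\nu)=2V_0(\lambda)V_0(\nu)+U(\lambda)W_0(\nu)+U(\nu)W_0(\lambda)$.
So the $r_j$ are regular on $J\setminus\Theta$. Fix $\lambda,\nu\in k$.
Eliminating $W_0$ and expanding $V_0/U$ in partial fractions, we get
\[
\frac{P(\lambda,\nu)}{U(\lambda)U(\nu)}
=\frac{F_0(\lambda)}{U(\lambda)^2}+\frac{F_0(\nu)}{U(\nu)^2}
-(\lambda-\nu)^2\left(\sum_i
\frac{\mu_i}{U_\lambda(\lambda_i)(\lambda-\lambda_i)(\nu-\lambda_i)}\right)^2 .
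\]
As $\lambda_g\to\infty$, the first two terms are $O(\lambda_g^{-2})$. In the sum,
the terms with $i<g$ are $O(\lambda_g^{-1})$, and the square of the term with
$i=g$ is asymptotic to $h_1\lambda_g^{-1}$. Therefore
\[
P(\lambda,\nu)=-h_1(\lambda-\nu)^2\,\widehat U(\lambda)\widehat U(\nu)\,\lambda_g
+O(\lambda_g^{1/2}).
\]
With \eqref{eq-r} this gives \eqref{eq-lead}, where
$\gamma=-h_1\sum_jt_j'\widehat U(t_j)/\Delta_\lambda(t_j)$. The last sum is the
combination of the coefficients of $\widehat U$ with the weights $\kappa_s$ of
\eqref{eq-kappa}. These are not all zero, so $\gamma\neq0$.
\end{proof}

By the two lemmas, $D$ preserves $E((\eps))$, and for $z\in E$ we have
$Dz\in\eps^{-1}D_0z+E[[\eps]]$. We can now determine the constants of $D_0$. The
same argument shows that the slow motion cannot be absorbed by an algebraic
correction.

\begin{thm}\label{thm-const}
Let $z\in E$ and $e_0,\dots,e_g\in k$ satisfy $D_0z=e_0+\sum_je_jr_j$. Then
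$e_0=\dots=e_g=0$ and $z\in k$.
\end{thm}

\begin{proof}
No prime divisor of $J$ is tangent to $D_0$. Otherwise its stabilizer would have
a nonzero Lie algebra, and so would contain a nonzero abelian subvariety. This is
impossible because $J$ is simple. It follows that if $z\in k(J)$ has a pole of
order $p\geq1$ along a prime divisor, then $D_0z$ has a pole of order exactly
$p+1$ there.

Suppose first that $z\in k(J)$. By Lemma~\ref{lem-slow},
$D_0z\in H^0(J,\cO_J(2\Theta))$. Hence $z\in H^0(J,\cO_J(\Theta))=k$. Then
$D_0z=0$, and all $e_j$ vanish by the same lemma.

In general, the mean of the conjugates of $z$ over $k(J)$ satisfies the same
equation. So all $e_j$ vanish and $D_0z=0$. The coefficients of the minimal
polynomial of $z$ over $k(J)$ are then killed by $D_0$. They lie in $k$ by the
first case, and so does $z$.
\end{proof}

\section{The Gauss--Manin connection along a generic solution}\label{sec-GM}

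The de Rham cohomology of $\Gamma$ is the $k$-vector space of dimension $2g$
\[
H=\mu\,k[\lambda,F_0^{-1}]\,d\lambda\ \big/\ d\bigl(\mu\,k[\lambda,F_0^{-1}]\bigr).
\]
A derivation of $k$ acts on $k(\Gamma)$, keeping $\lambda$ fixed, and so acts on
$H$. This is the Gauss--Manin connection. We write $\nabla_K$ and $\nabla_j$ for
the operators induced by $\partial_K$ and $\partial_j=\partial/\partial h_j$ on
$H$ and on $\Sym^2H$. For $\cH=H$ or $\cH=\Sym^2H$, the \emph{Gauss--Manin
connection along $y$} is $\cH\otimes_k\bbE$ with the operator
\[
\nabla_D(\eta\otimes z)=\eta\otimes Dz+\nabla_K\eta\otimes z
+\sum_j\nabla_j\eta\otimes a_jz .
\]
By Proposition~\ref{prop-mono}, $\cH$ has no proper nonzero subspace stable under
all of $\nabla_1,\dots,\nabla_g$. We show that the single operator $\nabla_D$ is
already enough.

\begin{thm}\label{thm-descent}
The differential modules $H\otimes_k\bbE$ and $\Sym^2H\otimes_k\bbE$ are
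irreducible.
\end{thm}

\begin{proof}
Let $\cW\subset\cH\otimes\bbE$ be a proper nonzero subspace stable under
$\nabla_D$. Fix a basis of $\cH$ over $k$, and choose a Pl\"ucker coordinate of
$\cW$ of least valuation. After reordering the basis, $\cW$ is the graph of a
matrix
\[
Q=\sum_{s\geq0}Q_s\,\eps^s,\qquad s\in\tfrac1n\mathbb Z,
\]
where the $Q_s$ have entries in $E$. A connection with block matrix $(G_{ab})$
preserves the graph of $Q$ if and only if the derivative of $Q$ equals
$QG_{11}+QG_{12}Q-G_{21}-G_{22}Q$. Call this expression $R_K(Q)$ for $\nabla_K$
and $R_j(Q)$ for $\nabla_j$. These are quadratic maps defined over $k$, and the
stability of $\cW$ says that
\begin{equation}\label{eq-Ric}
DQ=R_K(Q)+\sum_ja_jR_j(Q).
\end{equation}

Let $s\leq m$, and suppose that $Q_\sigma$ has entries in $k$ for all $\sigma<s$.
Put $Q^\flat=\sum_{\sigma<s}Q_\sigma\eps^\sigma$. Then
\[
DQ=\partial_KQ^\flat+\sum_ja_j\,\partial_jQ^\flat+\eps^{s-1}D_0Q_s
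+(\text{terms of order}>s-1).
\]
We compare the coefficients of $\eps^{s-1}$ in \eqref{eq-Ric}. Those of
$\partial_KQ^\flat$ and $R_K(Q)$ involve only the $Q_\sigma$ with $\sigma<s$, so
they have entries in $k$.

If $s<m$, the terms containing $a_j$ do not contribute, by Lemma~\ref{lem-slow}.
Thus $D_0Q_s$ has entries in $k$, and so has $Q_s$ by Theorem~\ref{thm-const}. By
induction this holds for all $s<m$.

For $s=m$ we then find that
\[
D_0Q_m+\sum_jr_j\bigl(\partial_jQ_0-R_j(Q_0)\bigr)
\]
has entries in $k$. Theorem~\ref{thm-const}, applied to each entry, gives
$\partial_jQ_0=R_j(Q_0)$ for all $j$. So the graph of $Q_0$ is a subspace of
$\cH$, of the same dimension as $\cW$, stable under every $\nabla_j$. This
contradicts Proposition~\ref{prop-mono}.
\end{proof}

\section{The intrinsic splitting and the variational equation}\label{sec-var}

Put $\cO=E[\lambda,F_0^{-1}]$ and $S=\cO\oplus\mu\cO$, a subring of the function
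field $E(\Gamma)$. The matrix $A$ has entries in $\cO[[\eps]]$, and $B$ has
entries in $\cO((\eps))$. The derivation $D$ and the partial derivatives in
\eqref{eq-D} act on $S((\eps))$, keeping $\lambda$ fixed, and commute with
$\partial_\lambda$.

Over $S$, the constant term $M_0$ of $M$ splits. Indeed, $M_0/\mu$ is an
involution which fixes the vector $(1,\phi)^{T}$, where $\phi=(\mu-V_0)/U$. For
$\PI$, the operator $D_0-\phi$ is the intrinsic right factor of \cite{MRZ} for the
limiting Schr\"odinger operator. The following proposition extends this splitting
to all orders in $\eps$.

\begin{prop}\label{prop-Y}
There is a traceless matrix $Y$ with entries in $\mu\cO[[\eps]]$ such that
$Y\equiv M_0/\mu$ modulo $\eps$, $Y^2=1$, and
\[
\eps^m\partial_\lambda Y=[A,Y],\qquad \eps DY=[B,Y].
\]
\end{prop}

\begin{proof}
The element $\rho=\Delta^{-1}\mu\,(F/F_0)^{1/2}$ of $\mu\cO[[\eps]]$ is a unit of
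$S[[\eps]]$, and $N=A/\rho$ satisfies $N^2=1$. The traceless matrices over
$S[[\eps]]$ are the direct sum of the multiples of $N$ and of
$N^\perp=\{Z:\tr(NZ)=0\}$. On $N^\perp$ we have $(\ad N)^2=4$.

For $Z\in\eps N^\perp$ the square $Z^2$ is scalar, and
$Y(Z)=(1-Z^2)^{1/2}N+Z$ has square $1$. The map
\[
Z\longmapsto\frac{\eps^m}{4\rho}\,[N,\partial_\lambda Y(Z)]
\]
is an $\eps$-adic contraction of $\eps N^\perp$. It preserves the matrices with
entries in $\mu\cO[[\eps]]$. Let $Z$ be its fixed point and $Y=Y(Z)$.

Put $X_1=\eps^m\partial_\lambda Y-[A,Y]$. Then $[N,X_1]=4\rho Z-4\rho Z=0$, so
$X_1$ is a multiple of $N$. From $Y^2=1$ we get $\tr(X_1Y)=0$. Since $\tr(NY)$ is
a unit, $X_1=0$.

Put $X_2=\eps DY-[B,Y]$. By \eqref{eq-Laxeps}, the operators
$\eps^m\partial_\lambda-\ad A$ and $\eps D-\ad B$ commute. Hence
$\eps^m\partial_\lambda X_2=[A,X_2]$, and again $\tr(X_2Y)=0$. If $X_2$ were
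nonzero, its lowest coefficient would commute with $M_0$ and be orthogonal to
$M_0$, so it would vanish. Thus $X_2=0$.
\end{proof}

For a partial derivative $\delta$ in \eqref{eq-D}, the form
$\tr(\delta A\cdot Y)\,d\lambda$ lies in $\mu\cO[[\eps]]\,d\lambda$. Taking
cohomology classes term by term and extending linearly, we obtain a map
\[
\Phi:\cT\otimes_L\bbE\longrightarrow H\otimes_k\bbE,\qquad
\Phi(\delta)=\bigl[\tr(\delta A\cdot Y)\,d\lambda\bigr].
\]

\begin{prop}\label{prop-Phi}
The map $\Phi$ is a nonzero morphism of differential modules.
\end{prop}

\begin{proof}
Let $\delta$ be one of the partial derivatives. By \eqref{eq-Laxeps} and
Proposition~\ref{prop-Y},
\begin{align*}
\eps D\tr(\delta A\cdot Y)-\eps\tr([D,\delta]A\cdot Y)
&=\tr\bigl(\delta(\eps DA)\,Y\bigr)+\tr\bigl(\delta A\,[B,Y]\bigr)\\
&=\eps^m\tr(\partial_\lambda\delta B\cdot Y)+\tr\bigl([\delta B,A]\,Y\bigr)\\
&=\eps^m\,\partial_\lambda\tr(\delta B\cdot Y).
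\end{align*}
In the second line we used $\tr([B,\delta A]Y)+\tr(\delta A[B,Y])=0$. In the third
we used $\tr([\delta B,A]Y)=\tr(\delta B[A,Y])$. The result, multiplied by
$d\lambda$, is exact. Hence $\nabla_D\Phi(\delta)=\Phi([D,\delta])$.

For $\delta=\partial_j$, the constant term of $\tr(\delta A\cdot Y)$ is
\[
\frac{\tr(\partial_jM_0\cdot M_0)}{\Delta\mu}=\frac{\partial_jF_0}{\Delta\mu}
=\frac{\lambda^{g-j}}{\mu}.
\]
The holomorphic form $\lambda^{g-j}d\lambda/\mu$ is not exact, so $\Phi\neq0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-A}}]
By Theorem~\ref{thm-descent} and Proposition~\ref{prop-Phi}, $\Phi$ is onto. Both
modules have dimension $2g$, so $\Phi$ is an isomorphism.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-B}}]
By Theorems~\ref{thm-A} and \ref{thm-descent}, the modules $\cT$ and $\Sym^2\cT$
are irreducible over $\bbE$. They are therefore irreducible over the differential
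subfield $\overline L$.

The constants of $\overline L$ form an algebraically closed field. Let $G$ be the
Galois group over $\overline L$. It is connected, and it lies in $\Sp(2g)$ because
the equation is Hamiltonian. Its Lie algebra is a $G$-stable subspace of
$\mathfrak{sp}(2g)$, which is the second symmetric power of the solution space.
By the Tannakian correspondence \cite[Chapter 2]{VPS}, this Lie algebra is zero
or all of $\mathfrak{sp}(2g)$. It is not zero, since $\cT$ is irreducible of
dimension greater than one.
\end{proof}

\section{Irreducibility of generic solutions}\label{sec-irr}

We return to the original variables. From now on we use only Theorem~\ref{thm-B},
but we apply it over varying base fields.

\begin{lem}\label{lem-sub}
Let $y$ be generic over $K$.
\begin{enumerate}
\item A differential field between $K$ and $\overline{K(y)}$ has transcendence
degree $0$ or $2g$ over $K$.
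\item If $\mathbf c$ is a tuple of constants in any differential extension, then
$y$ is generic over $K(\mathbf c)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $K_1$ is an intermediate differential field, the differentials of its elements
span a differential submodule of $\Omega_{\overline L/K}$. The dimension of this
submodule is the transcendence degree of $K_1$ over $K$. So part 1 follows from
Theorem~\ref{thm-B}.

By part 1, every constant of $K(y)$ is algebraic over $K$. A differential field
is linearly disjoint from the constants of any extension, over its own field of
constants \cite{Ko}. Hence $\mathbf c$ has the same transcendence degree over
$K(y)$ as over $K$, which gives part 2.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-C}}]
We may replace the fields in part 1 by their algebraic closures. By
Lemma~\ref{lem-sub}(1), the hypothesis of Theorem~\ref{thm-MP} holds for $y$. Its
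alternative (a) is excluded by Lemma~\ref{lem-sub}(2), applied over the field
$K_1$ of that alternative. So (b) holds. By Lemma~\ref{lem-sub}(1), the
differential field generated by $b_1$ over $K$ already has algebraic closure
$\overline{K(y)}$. Since $b_1$ is minimal over $K$, so is $y$. This is part 1.

For part 2 it is enough to treat one extension $K\subset K'$. If $y$ is not
generic over $K'$, it is algebraic over $K'$ by part 1. Then $K'$ has
transcendence degree at least $2g$ over $K$, which excludes the first kind of
extension.

For the other two kinds there is a differential field $K_1\supset K$,
algebraically independent from $K'(y)$ over $K$, such that $K'$ lies in an
extension of $K_1$ by constants. For a linear equation, let $K_1$ be generated by
a fundamental matrix of solutions whose entries are new indeterminates. For a
strongly normal extension, let $K_1$ be an independent isomorphic copy of $K'$;
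the required inclusion is then the definition of strong normality. Now $y$ is
generic over $K_1$ and algebraic over an extension of $K_1$ by constants. This
contradicts Lemma~\ref{lem-sub}(2).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-D}}]
If $y_1$ and $y_2$ are dependent, Theorem~\ref{thm-C} shows that each is algebraic
over the field generated by the other. They then have the same value of $g$. This
proves the last assertion.

Suppose that $y_1,\dots,y_n$ are dependent, that every proper subfamily is
independent, and that $n\geq3$. Replacing $K$ by $K(y_4,\dots,y_n)$, we may assume
that $n=3$. By Theorem~\ref{thm-C}, each $y_i$ is algebraic over the field
generated by the other two. Let $K_2=\overline{K(y_1,y_2)}$ and
$\Omega=\Omega_{K_2/K}$, and let $\Omega_i\subset\Omega$ be the submodule spanned
by the differentials of the coordinates of $y_i$. Then $\Omega$ is the direct sum
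of any two of $\Omega_1,\Omega_2,\Omega_3$. Hence
\[
\Omega_1\cong\Omega/\Omega_3\cong\Omega_2
\]
as differential modules over $K_2$.

The module $\Omega_2$ is defined over $K(y_2)$. Adjoin to $K(y_2)$ a fundamental
matrix for it whose entries are new indeterminates, and call the result $K_1$.
Then $y_1$ is generic over $K_1$, and $\Omega_1$ becomes trivial over
$\overline{K_1(y_1)}\supset K_2$. This contradicts Theorem~\ref{thm-B} over $K_1$.
\end{proof}

\begin{cor}\label{cor-analytic}
Consider $\PI$ with complex $c_j$, or $\Ga$ with $t_1=x$ and with complex
exponents and complex $t_2,\dots,t_g$. Let $x_0\in\bbC$, different from
$t_2,\dots,t_{g+2}$ in the second case. Let $\bbQ_0$ be the field generated over
$\bbQ$ by $x_0$ and the parameters. If the coordinates of $y(x_0)$ are
algebraically independent over $\bbQ_0$, then the analytic solution $y(x)$ is
generic over $\bbC(x)$. In particular Theorem~\ref{thm-C} applies to it with
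$K=\bbC(x)$.
\end{cor}

\begin{proof}
A nonzero polynomial relation for $y$ over $\bbQ_0[x]$ can be taken not divisible
by $x-x_0$. Setting $x=x_0$ would give a relation among the initial values. So $y$
is generic over $\bbQ_0(x)$, and hence over $\bbC(x)$ by Lemma~\ref{lem-sub}(2).
\end{proof}

\begin{ex}
Let $g=2$ and $c_1=c_2=0$. Then $u_1=-u/2$ and $u_2=(3u^2-u'')/8$, and
$(\mathrm P_2)$ is
\[
u''''-10\,uu''-5\,(u')^2+10\,u^3=16\,x .
\]
The spectral curve of Section~\ref{sec-field} is $\mu^2=\lambda^5+h_1\lambda+h_2$.
Take a solution whose values $u(0),u'(0),u''(0),u'''(0)$ are algebraically
independent over $\bbQ$. Suppose that it satisfies a nontrivial algebraic
differential equation of order at most three, with coefficients in some
differential field $K'\supset\bbC(x)$. By Theorem~\ref{thm-C} it is then
algebraic over $K'$. Moreover $K'$ cannot be built from $\bbC(x)$ by linear
equations, abelian functions and equations of order at most three.
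\end{ex}

\section{Concluding remarks}\label{sec-conc}

The hypothesis $g\geq2$ enters through Proposition~\ref{prop-mono}. For $g=1$ the
curves $\mu^2=\lambda^3+h_1$ and $\mu^2=h_1\Delta(\lambda)$ do not vary in moduli
with $h_1$. The results themselves change there. The solutions of Painlev\'e VI
found by Picard \cite{Ma01} are related by the addition law of an elliptic curve,
so Theorem~\ref{thm-D} fails for them. Our theorems show that no choice of
exponents produces such an exception in a Garnier system with $g\geq2$.

Two questions are left open. We do not classify the solutions that are not
generic, and in particular we do not prove that every solution of $\PI$ is generic
over $\bbC(x)$. We also do not determine which pairs of generic solutions are
algebraically dependent. Theorem~\ref{thm-D} reduces all relations among generic
solutions to that question.

\appendix

\section{Monodromy of the spectral curves}\label{app-mono}

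The argument below is of a standard kind; compare \cite{AC}.

\begin{prop}\label{prop-mono}
Neither $H$ nor $\Sym^2H$ has a proper nonzero $k$-subspace stable under
$\nabla_1,\dots,\nabla_g$. The Jacobian $J$ is simple over $k$.
\end{prop}

\begin{proof}
A proper nonzero abelian subvariety of $J$ would give a proper nonzero stable
subspace of $H$. So it is enough to prove the first assertion, which does not
involve the derivation of $K$. A stable subspace is defined over
$\overline{K_0(h_1,\dots,h_g)}$ for a finitely generated subfield $K_0\subset K$
containing the coefficients of $\Delta$. Embedding $K_0$ in $\bbC$, we may assume
that $K=\bbC$. The subspace then gives a flat subbundle with finitely many
branches. Its fibre is invariant under a subgroup of finite index of the monodromy
group. Hence it is enough to show that the Zariski closure of the monodromy group
has Lie algebra $\mathfrak m=\mathfrak{sp}(H_1)$, where $H_1$ is the first homology
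of a fibre with complex coefficients.

Homology modulo $2$ is the group of subsets of even cardinality of the $2g+1$
roots of $F_0$. The intersection pairing is the parity of the intersection of two
subsets \cite[Chapter IIIa]{Mu}. A loop around a simple collision of two roots
acts by a nonzero power of the transvection along a vanishing cycle. The class of
this cycle modulo $2$ is the pair of roots that collide. We claim that such pairs
form a connected graph on all the roots.

For $\PI$, take $F_0=\lambda^{2g+1}+\lambda+b$ and vary $b$. This is possible
because $g\geq2$. The polynomial $\lambda^{2g+1}+\lambda$ has simple critical
points with distinct critical values. So the local monodromies on the roots are
transpositions, and they generate a transitive group. For $\Ga$, the polynomial
$h$ has a root because $g\geq2$. Move this root around each of the other $2g$
roots of $\Delta h$. The claim follows in both cases.

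A spanning tree of the graph gives vanishing cycles $e_1,\dots,e_{2g}$. They form
a basis modulo $2$, and hence a basis of $H_1$. Two edges with a common vertex
have odd intersection number. So the graph which joins $a$ and $b$ when
$\langle e_a,e_b\rangle\neq0$ is connected.

Identify $\mathfrak{sp}(H_1)$ with $\Sym^2H_1$, with its Poisson bracket. The
transvections give $e_a^2\in\mathfrak m$. If $\langle e_b,e_c\rangle\neq0$, then
$[e_b^2,e_c^2]=4\langle e_b,e_c\rangle e_be_c$ shows that $e_be_c\in\mathfrak m$.
If also $e_ae_b\in\mathfrak m$, then
\[
[e_ae_b,e_c^2]=2\langle e_b,e_c\rangle\,e_ae_c+2\langle e_a,e_c\rangle\,e_be_c
\]
shows that $e_ae_c\in\mathfrak m$. By connectedness, $\mathfrak m$ contains all
products $e_ae_b$.
\end{proof}

\section{Extensions without intermediate fields}\label{app-MP}

Write $K\langle b\rangle$ for the differential field generated over $K$ by a tuple
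$b$. Call $b$ \emph{minimal over $K$} if it is not algebraic over $K$ and the
following holds. For every differential field $K'\supset K$, either $b$ is
algebraic over $K'$, or $K\langle b\rangle$ and $K'$ are algebraically independent
over $K$.

Moosa and Pillay \cite[Proposition 2.3]{MP} prove the following about a stationary
nonalgebraic type of finite rank with no proper fibrations. Either it is almost
internal to a minimal type that is not locally modular, or its realizations are
interalgebraic with finite tuples of independent realizations of a minimal type.
In differentially closed fields of characteristic zero, a minimal type that is not
locally modular is nonorthogonal to the constants. This is a theorem of Hrushovski
and Sokolovi\'c; see \cite{PZ} for a proof. In the language of differential
algebra the two results give the statement that we use.

\begin{thm}[\cite{MP,PZ}]\label{thm-MP}
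Let $K$ be an algebraically closed differential field of characteristic zero, and
let $K\langle y\rangle$ have finite positive transcendence degree $d$ over $K$.
Suppose that every intermediate differential field has transcendence degree $0$ or
$d$ over $K$. Then one of the following holds.
\begin{enumerate}
\item[(a)] There are a differential field $K_1\supset K$, algebraically
independent from $K\langle y\rangle$ over $K$, and a tuple of constants
$\mathbf c$, such that $y$ is algebraic over $K_1(\mathbf c)$.
\item[(b)] There are tuples $b_1,\dots,b_s$, each minimal over $K$, such that
$K\langle b_1,\dots,b_s\rangle$ and $K\langle y\rangle$ have the same algebraic
closure.
\end{enumerate}
\end{thm}

\end{document}
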